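\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\sP}{\mathsf P}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title[Percolation thresholds in high dimensions]{Percolation of avoided points and free-field level sets in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the percolation thresholds of the vacant set of random interlacements and of the level sets of the Gaussian Free Field on $\Z^d$ for large $d$. Their critical densities were known to be $d^{-1+o(1)}$. We prove that both are asymptotic to $1/(2d)$, as in Kesten's theorem for Bernoulli percolation, and we determine them up to an error $O(d^{-2})$. The first correction is negative and of order $d^{-2}\log d$. Both models therefore percolate at densities where Bernoulli site percolation does not, which confirms in high dimensions the prediction that their correlations help percolation. The link between the models can be interpreted through the Second Ray--Knight theorem, whose independent field acts on the avoided points as a white-noise thinning.
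\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The points that a random walk fails to visit form a natural percolation model with long-range dependence. For a walk run for time $uN^d$ on the torus of side $N$ in dimension $d\ge3$, their local limit is the vacant set $\VV^u$ of random interlacements. Sznitman~\cite{S10} and Sidoravicius and Sznitman~\cite{SS} showed that it has a phase transition at some $u_*\in(0,\infty)$. The level sets of the Discrete Gaussian Free Field (DGFF) likewise have a critical level $h_*\in(0,\infty)$; see Bricmont, Lebowitz and Maes~\cite{BLM}, Rodriguez and Sznitman~\cite{RS} and Drewitz, Pr\'evost and Rodriguez~\cite{DPR}. Both transitions are now known to be sharp~\cite{DGRS,DGRST}.

Much less is known about where the transitions occur. Sznitman~\cite{S11a,S11b} and Drewitz and Rodriguez~\cite{DR} proved that the two critical densities are $d^{-1+o(1)}$ as $d\to\infty$. This left open whether they obey the asymptotic $1/(2d)$ found by Kesten~\cite{K90} for Bernoulli percolation, and even whether they are of order $1/d$. A finer question is whether the positive correlations push the critical density \emph{below} that of Bernoulli site percolation. For the DGFF this is suggested by heuristics and by simulations; see~\cite{DPR} and Marinov and Lebowitz~\cite{ML}. We are not aware of a proof, for either model, on any $\Z^d$.

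Here we settle the first question and, for large $d$, also the second. Our interpretation of the link between the two models follows an idea of Abe and Biskup~\cite{AB}, who compared the avoided points of a planar random walk with a level set of the DGFF. They observed that the independent field in the Second Ray--Knight theorem cannot be discarded, but that on exceptional sets it acts as a white noise whose effect can be computed. In high dimensions, percolation occurs at exceptional levels, and a similar thinning appears along paths.

\subsection{Setting for the two models}
We write $D:=2d$ for the degree of $\Z^d$ and $|\cdot|$ for the $\ell^1$-norm. Let $\sP$ be the transition kernel of the simple random walk and $g:=\sum_{n\ge0}\sP^n$ its Green function. Put $g_0:=g(0,0)$ and $g(A,B):=\sum_{x\in A,\,y\in B}g(x,y)$. For finite $A\subset\Z^d$, let $g_A$ be the restriction of $g$ to $A\times A$ and set
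\begin{equation}
\EE_A(f):=\langle f,g_A^{-1}f\rangle,\qquad e_A:=g_A^{-1}1,\qquad \capa(A):=\EE_A(1)=\sum_{x\in A}e_A(x).
\end{equation}

The \emph{vacant set} $\VV^u$ is the random subset of $\Z^d$, decreasing in $u\ge0$, whose law is determined by
\begin{equation}
\label{E:vacant}
\PP(A\subseteq\VV^u)=e^{-u\capa(A)},\qquad A\text{ finite};
\end{equation}
see~\cite{S10}. The DGFF is the centered Gaussian field $\varphi$ with covariance $g$. We say that a random set \emph{percolates} if the origin lies in an infinite nearest-neighbor component of it with positive probability. Then $u_*$ is the supremum of the $u$ for which $\VV^u$ percolates, and $h_*$ is the supremum of the $h$ for which $\{\varphi>h\}$ does. The \emph{critical densities} are
\begin{equation}
p_{\rm c}^{\rm vac}:=\PP(0\in\VV^{u_*})=e^{-u_*/g_0}\qquad\text{and}\qquad p_{\rm c}^{\rm GFF}:=\PP(\varphi_0>h_*).
\end{equation}

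\section{Main results}

\subsection{Digression on earlier asymptotics}
The threshold of Bernoulli site percolation satisfies $p_{\rm c}^{\rm site}\ge1/(D-1)$ by path counting. Kesten~\cite{K90} showed $p_{\rm c}^{\rm site}\sim1/D$, and Heydenreich and Matzke~\cite{HM} obtained an expansion that begins with
\begin{equation}
\label{E:site}
p_{\rm c}^{\rm site}=\frac1D+\frac5{2D^2}+O(D^{-3}).
\end{equation}
For our models, the results of \cite{S11a,S11b,DR} read
\begin{equation}
\label{E:old}
u_*=\log d+o(\log d)\qquad\text{and}\qquad \tfrac12h_*^2=\log d+o(\log d).
\end{equation}
An analogue of Kesten's theorem requires the errors in \eqref{E:old} to be brought down to $o(1)$. We will bring them down to $O(1/d)$.

\subsection{Avoided points and level sets}
For the vacant set we obtain:

\begin{theorem}[Avoided points]
\label{thm-vac}
As $d\to\infty$,
\begin{equation}
\label{E:ustar}
u_*=\Bigl(1+\frac3D\Bigr)\log D+O\Bigl(\frac1D\Bigr)
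\end{equation}
and
\begin{equation}
\label{E:pvac}
p_{\rm c}^{\rm vac}=\frac1D-\frac{2\log D}{D^2}+O\Bigl(\frac1{D^2}\Bigr).
\end{equation}
\end{theorem}

To state the result for the DGFF, let $\fn$ be the standard normal density and set
\begin{equation}
\sigma:=1-\frac3D,\qquad R(h):=\int_0^\infty e^{-hs}\,\fn(s)\,ds=e^{h^2/2}\int_h^\infty\fn(s)\,ds .
\end{equation}

\begin{theorem}[Level sets]
\label{thm-gff}
As $d\to\infty$,
\begin{equation}
\label{E:hstar}
D\,R(h_*)\,e^{-\sigma h_*^2/2}=1+O\Bigl(\frac1D\Bigr)
\end{equation}
and
\begin{equation}
\label{E:pgff}
p_{\rm c}^{\rm GFF}=\frac1D-\frac{2\log D-\log\log D}{D^2}+O\Bigl(\frac1{D^2}\Bigr).
\end{equation}
Moreover,
\begin{equation}
\label{E:gap}
u_*-\tfrac12h_*^2=\tfrac12\log(4\pi\log D)+o(1).
\end{equation}
\end{theorem}

Formula \eqref{E:gap} quantifies the loss in Lupu's inequality $h_*\le\sqrt{2u_*}$ from~\cite{Lupu}. The two expansions and the bound $p_{\rm c}^{\rm site}\ge1/(D-1)$ immediately give:

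\begin{corollary}[Correlations help percolation]
\label{cor-help}
For all sufficiently large $d$,
\begin{equation}
p_{\rm c}^{\rm vac}<p_{\rm c}^{\rm GFF}<\frac1{2d}<p_{\rm c}^{\rm site}.
\end{equation}
\end{corollary}

\subsection{White-noise thinning}
Both theorems come from one criterion. We consider a random set $\OO$, with parameters $u\ge0$ and $\rho\in(0,1]$, of either of the following types:
\begin{enumerate}
\item[(V)] $\OO$ is obtained from $\VV^u$ by keeping each vertex independently with probability $\rho$;
\item[(G)] $\OO=\{\varphi>h\}$ for some $h\ge0$, in which case $u:=h^2/2$ and $\rho:=R(h)$.
\end{enumerate}

\begin{theorem}[Thinning criterion]
\label{thm-main}
There are $C_0,d_0<\infty$ such that, for all $d\ge d_0$ and $\OO$ of either type:
\begin{enumerate}
\item[(1)] if $\rho^{-1}e^{\sigma u}\le D-C_0$, then $\OO$ percolates;
\item[(2)] if $\rho^{-1}e^{\sigma u}\ge D+C_0$, then $\OO$ does not percolate.
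\end{enumerate}
\end{theorem}

At this precision, the level set at height $h$ thus has the same threshold as the vacant set at intensity $h^2/2$ thinned by a white noise of density $R(h)$.

\section{Main ideas, extensions and outline}

\subsection{Main ideas}
Sznitman's version~\cite{S12} of the Second Ray--Knight theorem states that, if $\ell^u$ is the occupation time of the interlacement and $\eta$ is an independent DGFF, then
\begin{equation}
\label{E:iso}
\ell^u+\tfrac12\eta^2\ \overset{\rm law}=\ \tfrac12(\varphi-h)^2,\qquad h=\sqrt{2u}.
\end{equation}
The left-hand side vanishes at the avoided points where $\eta$ vanishes as well. We use an analogue of this relation at the level of densities. If $\psi_A$ is the density of the DGFF restricted to a finite set $A$, then expanding $\EE_A(h+\xi)$ gives
\begin{equation}
\label{E:factor}
\psi_A(h+\xi)=\PP(A\subseteq\VV^u)\;e^{-h\langle e_A,\xi\rangle}\,\psi_A(\xi),\qquad \xi\in\mathbb R^A.
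\end{equation}
The first factor accounts for the avoided points and the rest for the independent field. In the spirit of~\cite{AB}, we show that the latter may be replaced by the product $\prod_{x\in A}e^{-h\xi_x}\fn(\xi_x)$, whose integral over $\xi>0$ is $R(h)^{|A|}$. Along typical paths this costs a factor $1+O(1/D)$ per vertex.

It remains to understand the capacity of a path. A random walk returns to an isolated point with probability about $1/D$. From a point inside a path it can also step to one of two neighbors, so it returns to the path with probability about $3/D$. The capacity per vertex is thus about $\sigma$, and the expected number of open continuations of a path is about $D\rho e^{-\sigma u}$. Since $u\approx\log D$, the two neighbors contribute a factor $1+2D^{-1}\log D$. This dominates the $O(1/D)$ effects of the lattice geometry.

To prove part (1) of Theorem~\ref{thm-main}, we apply the second moment method to a random path, following an idea of Kesten for oriented percolation (see Cox and Durrett~\cite{CD}). Oriented paths have only $D/2$ choices per step, while we need $D-O(1)$. We therefore use long pieces of a walk with finite memory, a device familiar from Kesten's work~\cite{K64} on self-avoiding walks, and join them by short oriented segments. For part (2) we use the first moment method on well-separated paths arranged along a binary tree. Such trees are due to Sznitman; our use of them follows R\'ath~\cite{Rath}.

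\subsection{Extensions and refinements}
We mention two problems that we do not solve.

\smallskip\noindent
\textsl{The next coefficient:} We expect the $O(D^{-2})$ terms in \eqref{E:pvac} and \eqref{E:pgff} to have a limit after multiplication by $D^2$. Finding it would require keeping track of closed vertices next to a path, as is already the case for the coefficient $5/2$ in \eqref{E:site}.

\smallskip\noindent
\textsl{Low dimensions:} Our $d_0$ is very large. The comparison with $p_{\rm c}^{\rm site}$ should hold for all $d\ge3$, but the present method gives no information for small $d$.

\subsection{Outline}
Section~\ref{sec4} collects Green function estimates and carries out the reduction to white noise. The two parts of Theorem~\ref{thm-main} are proved in Sections~\ref{sec5} and~\ref{sec6}. Theorems~\ref{thm-vac} and~\ref{thm-gff} are deduced in Section~\ref{sec7}.

\section{Green function estimates and white noise}
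\label{sec4}
Fix once and for all
\begin{equation}
r:=44,\qquad k:=6r+26,\qquad \kappa:=13\log D.
\end{equation}
The letter $C$ denotes constants that do not depend on $d,u,\rho,h$ or $C_0$. All statements are for $d$ sufficiently large. We will often use that a ball of radius $n$ has at most $(D+1)^n$ points.

The function $R$ is decreasing, while $tR(t)=\int_0^\infty e^{-s}\fn(s/t)\,ds$ increases to $(2\pi)^{-1/2}$. Hence
\begin{equation}
\label{E:R}
R(t)\le R(at)\le a^{-1}R(t),\qquad t\ge0,\ a\in(0,1].
\end{equation}
By monotonicity of $\OO$ in its parameters, it suffices to prove Theorem~\ref{thm-main} when $\rho^{-1}e^{\sigma u}=D\pm C_0$. We may thus assume throughout that
\begin{equation}
\label{E:range}
u\le\tfrac32\log D\qquad\text{and, in case (G),}\qquad \log D\le h^2\le3\log D.
\end{equation}

\subsection{The Green function}
Let $\fp_j:=\sup_x\sP^j(0,x)$. This sequence is non-increasing, and $\fp_{2j}=\sP^{2j}(0,0)$ by the Cauchy--Schwarz inequality.

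\begin{lemma}[Green function bounds]
\label{lemma-green}
We have $\fp_{2j}\le(2j-1)!!\,D^{-j}$ for $j\ge1$ and $\sum_{j\ge n}\fp_j\le(Dn)^{-5}$ for $n\ge r$. Moreover, $g_0=1+D^{-1}+O(D^{-2})$ and
\begin{equation}
g(0,x)\le\begin{cases}
D^{-1}+CD^{-2},&|x|=1,\\
CD^{-2},&|x|\ge2,\\
(D|x|)^{-5},&|x|\ge r.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The steps of a closed walk can be matched into opposite pairs, which gives the first bound. For $r\le j\le D^2$ it implies $\fp_j\le CD^{-22}\le(Dj)^{-7}$.

Next, $\fp_{2j}$ is the average of $\hat\sP(\theta)^{2j}$ over $[-\pi,\pi]^d$, where $\hat\sP(\theta):=d^{-1}\sum_i\cos\theta_i$. The bounds $\hat\sP^{2j}\le e^{-2j(1-\hat\sP)}+e^{-2j(1+\hat\sP)}$ and $1-\cos t\ge2t^2/\pi^2$ give $\fp_{2j}\le2(d/j)^{d/2}$. So for $j\ge D^2$ we get $\fp_j\le2(2/\sqrt j)^{d/2}\le j^{-14}\le(Dj)^{-7}$. Summation over $j\ge n$ proves the second bound.

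In particular, $\sum_{j\ge4}\fp_j\le CD^{-2}$. The remaining claims follow because $\sP^2(0,0)=1/D$, $\sP^2(0,x)\le2/D^2$ for $x\ne0$, and $\fp_3\le3/D^2$.
\end{proof}

\subsection{Overlapping sets}
We recall some standard facts. Let $Q_A(x,y)$ be the probability that the walk from $x\in A$ returns to $A$ and first does so at $y$. Then $g_A=\sum_nQ_A^n$, and so
\begin{equation}
\label{E:Q}
g_A^{-1}=I-Q_A.
\end{equation}
In particular, $e_A(x)$ is the probability of no return to $A$. Looking at the first two steps of the walk shows
\begin{equation}
\label{E:escape}
e_A(x)\le\sigma+2D^{-2}\qquad\text{if $x\in A$ has at least two neighbors in }A.
\end{equation}
Completing the square gives
\begin{equation}
\label{E:var}
\EE_A(f)=\max_{\mu\in\mathbb R^A}\bigl\{2\langle\mu,f\rangle-\langle\mu,g\mu\rangle\bigr\}.
\end{equation}
Finally, the covariance of $\varphi$ given its values on a finite set $T$ is $g^T=g-g\,g_T^{-1}g$, the Green function of the walk killed on $T$. Thus $0\le g^T\le g$, and $g^T(x,x)\ge1$ for $x\notin T$. Since $\det g_A$ is a product of conditional variances,
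\begin{equation}
\label{E:det}
1\le\det g_A\le g_0^{|A|}.
\end{equation}
The empty set has $\EE_\emptyset=0$ and $\det g_\emptyset=1$.

\begin{lemma}[Overlapping sets]
\label{lemma-overlap}
Let $A,B$ be finite, $S:=A\cap B$ and $\Gamma:=g(A\setminus B,B\setminus A)$. For every $f\colon A\cup B\to[0,M]$,
\begin{equation}
\label{E:energy}
\EE_A(f)+\EE_B(f)-\EE_{A\cup B}(f)-\EE_S(f)\le2M^2\Gamma.
\end{equation}
Moreover,
\begin{equation}
\label{E:detratio}
\frac{\det g_A\,\det g_B}{\det g_{A\cup B}\,\det g_S}\le e^{\Gamma}.
\end{equation}
\end{lemma}

\begin{proof}
For $T\in\{A,B,S\}$ let $\mu_T:=g_T^{-1}f$, extended by zero. By \eqref{E:Q} we have $|\mu_T|\le M$. Put $\nu_A:=\mu_A-\mu_S$ and $\nu_B:=\mu_B-\mu_S$. Both $g\nu_A$ and $g\nu_B$ vanish on $S$. Hence $\langle\nu_A,g\nu_A\rangle=\EE_A(f)-\EE_S(f)$, and likewise for $B$. Taking $\mu:=\mu_S+\nu_A+\nu_B$ in \eqref{E:var} gives
\[
\EE_{A\cup B}(f)\ge\EE_A(f)+\EE_B(f)-\EE_S(f)-2\langle\nu_A,g\nu_B\rangle.
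\]
As $g\nu_B=0$ on $S$, we may replace $g$ by $g^S$ in the last term. Only pairs in $(A\setminus B)\times(B\setminus A)$ then contribute, so $\langle\nu_A,g\nu_B\rangle\le M^2\Gamma$. This is \eqref{E:energy}.

Next enumerate $A\setminus B$ as $x_1,x_2,\dots$ and let $T_i:=S\cup\{x_1,\dots,x_{i-1}\}$. The ratio in \eqref{E:detratio} equals $\prod_ig^{T_i}(x_i,x_i)/g^{T_i\cup B}(x_i,x_i)$. In the $i$-th factor the denominator is at least one. By the Markov property at the hitting time of $B\setminus A$, the numerator exceeds it by at most $g(\{x_i\},B\setminus A)$. The claim follows.
\end{proof}

\subsection{The independent field as white noise}
The next two lemmas contain everything we need about the law of $\OO$.

\begin{lemma}[Second moments]
\label{lemma-second}
For finite $A\subset\Z^d$ there are random variables $Y_A\ge0$, with mean one and vanishing unless $A\subseteq\OO$, such that, with $S$ and $\Gamma$ as in Lemma~\ref{lemma-overlap},
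\begin{equation}
\E(Y_AY_B)\le\Bigl(\frac{1+1/D}\rho\Bigr)^{|S|}e^{u\capa(S)+\kappa\Gamma}.
\end{equation}
\end{lemma}

\begin{proof}
In case (V), take $Y_A:=1_{\{A\subseteq\OO\}}/\PP(A\subseteq\OO)$. The bound follows from \eqref{E:vacant}, from \eqref{E:energy} with $f=1$, and from $2u\le\kappa$.

In case (G), let $q(s):=e^{-hs}\fn(s)1_{(0,h]}(s)/\rho'$, where $\rho'$ makes $q$ a probability density. Since $\int_h^\infty e^{-hs}\fn(s)\,ds\le e^{-3h^2/2}R(h)$, Lemma~\ref{lemma-green} and \eqref{E:range} give $\sqrt{g_0}/\rho'\le(1+1/D)/\rho$. Set
\[
Y_A:=\frac1{\psi_A(\varphi)}\prod_{x\in A}q(\varphi_x-h).
\]
This has mean one, and
\[
\E(Y_AY_B)=\int\frac{\psi_{A\cup B}\,\psi_S}{\psi_A\,\psi_B}(h+\xi)\;\frac{\prod_{x\in S}q(\xi_x)}{\psi_S(h+\xi)}\prod_{x\in A\cup B}q(\xi_x)\,d\xi_x .
\]
By Lemma~\ref{lemma-overlap} with $M=2h$, the first ratio is at most $e^{(4h^2+1/2)\Gamma}\le e^{\kappa\Gamma}$. For the second ratio, note that $e_S\le1$ and that \eqref{E:Q} gives $\EE_S(\xi)\le\sum_{x\in S}\xi_x^2$ when $\xi\ge0$. So \eqref{E:factor} and \eqref{E:det} yield
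\[
\psi_S(h+\xi)\ge e^{-u\capa(S)}\prod_{x\in S}\frac{e^{-h\xi_x}\fn(\xi_x)}{\sqrt{g_0}}\ge e^{-u\capa(S)}\prod_{x\in S}\frac{\rho'}{\sqrt{g_0}}\,q(\xi_x).
\]
Inserting both estimates into the integral proves the lemma.
\end{proof}

\begin{lemma}[First moments]
\label{lemma-first}
Let $A$ be finite. Suppose $\sigma_x\in(0,1]$ are such that $\EE_A(f)\ge\sum_{x\in A}\sigma_xf_x^2$ for all $f\ge0$. Then
\begin{equation}
\PP(A\subseteq\OO)\le\prod_{x\in A}\sigma_x^{-1}\rho\,e^{-\sigma_xu}.
\end{equation}
\end{lemma}

\begin{proof}
In case (V), take $f=1$ and use \eqref{E:vacant}. In case (G), \eqref{E:det} gives $\psi_A(f)\le\prod_x\fn(\sqrt{\sigma_x}f_x)$ for $f\ge0$. We have
\[
\int_h^\infty\fn(\sqrt{\sigma_x}s)\,ds=\sigma_x^{-1/2}R(\sqrt{\sigma_x}h)\,e^{-\sigma_xu},
\]
so the claim follows from \eqref{E:R}.
\end{proof}

\section{Existence of an infinite cluster}
\label{sec5}
We will use Khas'minskii's lemma in the following form. If $(a_j)$ is non-negative and adapted, and $\bE(\sum_{j>i}a_j\mid\FF_i)\le1/2$ for all $i$, then $\bE(\prod_{j>i}(1+a_j)\mid\FF_i)\le2$ for all $i$. It is proved by expanding the product.

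\subsection{Strands}
A \emph{layer} is a set of the form $\{a\}\times\Z^{d-4}$ with $a\in\Z^4$. Put $L:=D^2$. Under $\bP^z$, let $X=(X_0,\dots,X_L)$ be the walk from $z$ that stays in the layer of $z$ and picks each step uniformly among the unit vectors along axes not used in the preceding $k-1$ steps. Let $(\FF_i)$ be its filtration. There are always at least
\[
D':=D-2k-6
\]
choices, and $|X_{i+j}-X_i|=j$ for $j\le k$. The displacement over $j\le k$ consecutive steps determines these steps up to their order. Applying this to the last $j\wedge k$ steps gives
\begin{equation}
\label{E:atom}
\bP^z(X_{i+j}=y\mid\FF_i)\le CD^{-(j\wedge k)}.
\end{equation}

Call a path $(x_0,\dots,x_L)$ in a layer a \emph{strand} if $|x_i-x_j|\ge|i-j|\wedge2r$ for all $i,j$. For $X$ this condition can only fail when $|i-j|>k$. So \eqref{E:atom} gives
\begin{equation}
\label{E:strand}
\bP^z(X\text{ is a strand})\ge1-CL^2D^{2r-k}\ge\tfrac12.
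\end{equation}
We identify self-avoiding paths with their ranges. If $B$ is a strand, $x\in B$ and $j<2r$, then at most two points of $B$ are at distance $j$ from $x$. Moreover, at most $2r$ points of $B$ are at distance less than $r$ from any given point of $\Z^d$. Lemma~\ref{lemma-green} then implies
\begin{equation}
\label{E:potential}
g(\{x\},B\setminus\{x\})\le C/D,\qquad x\in\Z^d.
\end{equation}

\subsection{Interaction with one strand}
Fix a strand $B$ and a number $w\ge1$, and let $v(x):=\kappa\,g(\{x\},B\setminus\{x\})$. Run $X$ in the layer of $B$. A time $i$ with $X_i\in B$ is a \emph{visit}. A visit is \emph{inner} if $i-1$ is also a visit, and it is an \emph{entry} otherwise. Define
\begin{equation}
\label{E:W}
W:=\prod_{i=0}^L\omega_i,\qquad\omega_i:=\begin{cases}
w,&i\text{ is an inner visit},\\
2w,&i\text{ is an entry},\\
e^{v(X_i)},&i\text{ is not a visit}.
\end{cases}
\end{equation}
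Let $\mathcal N$ be the event that $X$ comes to distance less than $r$ from $B$.

\begin{lemma}[One strand]
\label{lemma-strand}
There is a constant $C_1$ such that, if $w\le D'-C_1$, then for all $z,y$ in the layer of $B$,
\begin{align}
\bE^z(W)&\le CD^2,\label{E:a}\\
\bE^z(W;X_L=y)&\le CD^{6-k/2},\label{E:b}\\
\textstyle\sum_{z'}\bE^{z'}(W;\mathcal N)&\le CD^{r+6},\label{E:c}
\end{align}
where $z'$ ranges over that layer. On the complement of $\mathcal N$ we have $W\le1+C\kappa/D$.
\end{lemma}

\begin{proof}
\emph{Step 1: stretches outside $B$.} By \eqref{E:potential}, $v\le C\kappa/D$. At distance at least $r$ from $B$ we have $v\le\kappa(L+1)D^{-5}$, which already proves the last claim. Given $\FF_i$, the probability that $X_j$ is closer to $B$ than $r$ is at most $CLD^{r-k}$ for $j\ge i+k$. Therefore
\[
\bE^z\Bigl(\sum_{j>i}v(X_j)\Bigm|\FF_i\Bigr)\le C\kappa/D.
\]
Khas'minskii's lemma with $a_j:=e^{2v(X_j)}-1$ now shows that, for every stopping time $\tau\le L$,
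\begin{equation}
\label{E:khas}
\bE^z\bigl(e^{2\sum_{j>\tau}v(X_j)}\bigm|\FF_\tau\bigr)\le2.
\end{equation}
With \eqref{E:atom} and the Cauchy--Schwarz inequality, this gives
\begin{equation}
\label{E:long}
\bE^z\Bigl(e^{\sum_{j>\tau}v(X_j)};\ X_j\in B\cup\{y\}\text{ for some }j\ge\tau+k\Bigm|\FF_\tau\Bigr)\le CD^{2-k/2}.
\end{equation}

\emph{Step 2: from one visit to the next.} Suppose that $i$ is a visit and condition on $\FF_i$. Let $i+j$ be the next visit, if there is one. We estimate the mean of $\omega_{i+1}\cdots\omega_{i+j}$.

If $j=1$, the next visit is inner and the product is $w$. This has probability at most $2/D'$. If $i$ is itself inner, the probability is at most $1/D'$, because $X$ does not backtrack.

If $2\le j<k$, the product is at most $4w$. By \eqref{E:atom}, the probability that $X_{i+j}\in B$ is at most $CD^{-j}$ for $j<2r$, since only two points of $B$ are at distance $j$ from $X_i$. For $j\ge2r$ it is at most $CLD^{-2r}$. These values of $j$ thus contribute at most $C/D$. By \eqref{E:long}, so do the values $j\ge k$. Let $C_2/D$ be a bound on the total contribution of $j\ge2$; it holds for all $w\le D$.

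Put $\chi_i:=1$ at inner visits and $\chi_i:=3$ at entries, and take $C_1:=3C_2+1$. Then
\[
\frac w{D'}+\frac{3C_2}D\le1-\frac1D\qquad\text{and}\qquad\frac{2w}{D'}+\frac{3C_2}D\le3\Bigl(1-\frac1D\Bigr).
\]
So the conditional mean of $\omega_{i+1}\cdots\omega_{i+j}\,\chi_{i+j}$, on the event that a next visit exists, is at most $(1-1/D)\chi_i$.

Now let $\tau\le L$ be a stopping time and let $\tau_0<\tau_1<\dots$ be the visits at or after $\tau$, set to $\infty$ when they do not exist. Using \eqref{E:khas} before $\tau_0$ and iterating the last bound, we get
\begin{equation}
\label{E:visits}
\bE^z\Bigl(\prod_{j=\tau}^{\tau_n}\omega_j;\ \tau_n\le L\Bigm|\FF_\tau\Bigr)\le12D\Bigl(1-\frac1D\Bigr)^n.
\end{equation}
Summing over the index of the last visit, and using \eqref{E:khas} after it or when there is no visit, gives
\begin{equation}
\label{E:rest}
\bE^z\Bigl(\prod_{j=\tau}^L\omega_j\Bigm|\FF_\tau\Bigr)\le CD^2.
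\end{equation}

\emph{Step 3: conclusion.} The choice $\tau=0$ in \eqref{E:rest} proves \eqref{E:a}. For \eqref{E:c}, apply \eqref{E:rest} at the first time that $X$ is closer to $B$ than $r$. The weight collected before that time is at most $2$, and translation invariance gives $\sum_{z'}\bP^{z'}(\mathcal N)\le(L+1)^2(D+1)^r$.

For \eqref{E:b}, list the times $0$, $L$ and all visits in increasing order. If all gaps in this list are shorter than $k$, there are at least $L/k-1$ visits. By \eqref{E:visits} and \eqref{E:khas}, this case contributes at most $CD^2(1-1/D)^{L/k-2}\le CD^2e^{-D/k}$.

Otherwise there are consecutive times $\tau<\tau'$ in the list with $\tau'\ge\tau+k$ and $X_{\tau'}\in B\cup\{y\}$. Split $W$ into the weights up to $\tau$, those strictly between $\tau$ and $\tau'$, and those from $\tau'$ on. The third factor has conditional mean at most $CD^2$ by \eqref{E:rest}. The second then contributes at most $CD^{2-k/2}$ by \eqref{E:long}. The mean of the first, summed over the position of $\tau$ in the list, is at most $CD^2$ by \eqref{E:visits}. This proves \eqref{E:b}.
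\end{proof}

\subsection{Long paths}
Let $\epsilon_1,\epsilon_2,\dots$ be independent and uniform on the four standard basis vectors of $\Z^4$, and let $U_b:=\epsilon_1+\dots+\epsilon_b$. Given $n\ge1$, we build a path $\gamma$ from the origin out of strands $0,1,\dots,n$. Strand $b$ lies in the layer $\{rU_b\}\times\Z^{d-4}$. Its increments are those of an independent copy of $X$ conditioned to be a strand. For $b\ge1$, the end of strand $b-1$ is joined to the start of strand $b$ by $r$ steps in direction $\epsilon_b$. The $r-1$ vertices in between form \emph{connector} $b$.

The sum of the first four coordinates is constant on strands and increases along connectors, so $\gamma$ is self-avoiding. For a finite set $S$, let $t(S)$ be the number of its points with fewer than two neighbors in $S$.

\begin{lemma}[Two long paths]
\label{lemma-long}
Let $1\le w\le D'-C_1$, let $\gamma'$ be an independent copy of $\gamma$, and put $S:=\gamma\cap\gamma'$. Then, uniformly in $n$,
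\begin{equation}
\label{E:twopaths}
\bE\Bigl(w^{|S|}\,2^{t(S)/2}\,e^{\kappa g(\gamma\setminus\gamma',\,\gamma'\setminus\gamma)}\Bigr)\le CD^{r+2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Delta_b:=U_b-U_b'$ and
\[
J:=\{0\le b\le n\colon\Delta_b=0\},\qquad H:=\sum_{b\ge0}(1+|\Delta_b|)^{-4}.
\]
Note that $|J|\le H$. A strand of $\gamma$ shares a layer with a strand of $\gamma'$ exactly when both have the same index $b\in J$. For such $b$, let $W_b$ and $\mathcal N_b$ be the weight and the event of Lemma~\ref{lemma-strand}, with $X$ the $b$-th strand of $\gamma$ and $B$ that of $\gamma'$. Set $\widehat W_b:=D^rW_b$ on $\mathcal N_b$ and $\widehat W_b:=W_b$ off it. For $b\notin J$ set $\widehat W_b:=1$.

\emph{Step 1: a pointwise bound.} We claim that the random variable in \eqref{E:twopaths} is at most
\begin{equation}
\label{E:pointwise}
e^{C\kappa H/D}\prod_{b=0}^n\widehat W_b.
\end{equation}
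In a run of consecutive visits, only the first and the last can contribute to $t(S)$. So $W_b$ accounts for the points of $S$ in strand $b$, and for the pairs in $g(\gamma\setminus\gamma',\gamma'\setminus\gamma)$ within its layer.

A vertex of a connector determines the whole connector and its index. If connector $b$ of $\gamma$ meets $\gamma'$, it is therefore shared entirely and each of its vertices has two neighbors in $S$. In that case $b\in J$ and $\mathcal N_b$ occurs, so the factor $D^r\ge w^{r-1}$ accounts for the connector.

It remains to bound the sum of $g$ over all other pairs. Let \emph{block} $b$ consist of connector $b$ and strand $b$. Consider block $b$ of $\gamma$ and block $b'$ of $\gamma'$, and put $\lambda:=|U_b-U'_{b'}|$.
\begin{itemize}
\item If $\lambda\ge3$, the blocks are at distance at least $r(\lambda-2)$. By Lemma~\ref{lemma-green} they contribute at most $CL^2(D\lambda)^{-5}$.
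\item If $\lambda\in\{1,2\}$, the two strands are at distance at least $r$ and contribute at most $CL^2D^{-5}$.
\item If $\lambda\le2$, each connector vertex contributes at most $C/D$, by \eqref{E:potential} and Lemma~\ref{lemma-green}.
\end{itemize}
The total for the two blocks is thus at most $CD^{-1}(1+\lambda)^{-5}$. Since $\lambda\ge|b-b'|$ and $\lambda\ge|\Delta_b|-|b-b'|$, we have $3\lambda\ge|b-b'|+|\Delta_b|$. Summation over $b'$ and $b$ gives at most $CH/D$, which proves \eqref{E:pointwise}.

\emph{Step 2: averaging over the strands of $\gamma$.} Condition on $\gamma'$ and on $(\epsilon_b)$. Under this conditioning, define
\[
m_b:=\bE\prod_{a<b}\widehat W_a,\qquad\nu_b(z):=\bE\Bigl(\prod_{a<b}\widehat W_a;\text{ strand $b$ of $\gamma$ starts at }z\Bigr).
\]
All weights are at least one, so $m_b$ is non-decreasing. By \eqref{E:strand}, conditioning $X$ to be a strand increases the mean of a non-negative variable by at most a factor of two. Hence \eqref{E:a} gives $m_1\le CD^{r+2}$.

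For $1\le b\le n$, we use \eqref{E:b} if $b-1\in J$ and \eqref{E:atom} otherwise to get
\[
\sup_z\nu_b(z)\le CD^{r+6-k/2}\,m_{b-1}\le CD^{r+6-k/2}\,m_b.
\]
If $b\notin J$, then $m_{b+1}=m_b$. If $b\in J$, we split according to $\mathcal N_b$ and use \eqref{E:c}. As $k/2=3r+13$, this yields
\[
m_{b+1}\le\Bigl(1+\frac{C\kappa}D\Bigr)m_b+CD^{2r+6}\sup_z\nu_b(z)\le\Bigl(1+\frac{C\kappa}D\Bigr)m_b.
\]
We conclude that $m_{n+1}\le CD^{r+2}e^{C\kappa H/D}$.

\emph{Step 3: averaging over the connectors.} The process $\Delta$ is an irreducible random walk on the three-dimensional lattice $\{y\in\Z^4\colon\sum_iy_i=0\}$, and its law does not depend on $d$. It is transient, and $(1+|y|)^{-4}$ is summable over this lattice. So the mean of $H$ is at most $C$, uniformly in the starting point of $\Delta$. As $\kappa/D\to0$, Khas'minskii's lemma gives $\bE\,e^{C\kappa H/D}\le3$. Combined with Steps 1 and 2, this proves the lemma.
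\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(1)]
Put $w:=(1+1/D)\rho^{-1}e^{u(\sigma+2D^{-2})}$. By \eqref{E:range} we have $w\le D-C_0+2$, which is at most $D'-C_1$ once $C_0\ge C_1+2k+8$.

Write $\capa(S)=\sum_{x\in S}e_S(x)$ in Lemma~\ref{lemma-second}. By \eqref{E:escape}, a point with two or more neighbors in $S$ contributes a factor at most $w$. Any other point contributes at most $we^{3u/D}\le\sqrt2\,w$. So $\E(Y_\gamma Y_{\gamma'})$ is bounded by the random variable in \eqref{E:twopaths}.

Let $Z_n:=\bE(Y_\gamma)$, where the average is over the path only. Then $\E Z_n=1$ and $\E Z_n^2\le CD^{r+2}$, so
\[
\PP(Z_n>0)\ge C^{-1}D^{-r-2}
\]
for every $n$. On $\{Z_n>0\}$, the component of the origin in $\OO$ has at least $n$ vertices. Letting $n\to\infty$ shows that $\OO$ percolates.
\end{proof}

\section{Absence of an infinite cluster}
\label{sec6}
Put $N:=D^3$. A \emph{segment} is a nearest-neighbor path $\gamma=(\gamma_1,\dots,\gamma_N)$ with $|\gamma_i-\gamma_j|\ge2$ whenever $|i-j|\ge2$. Every vertex of an infinite connected set is the start of a segment inside that set: take a geodesic for the intrinsic distance.

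\subsection{Returns of a segment}
For any path with $N$ vertices, say that indices $i$ and $j$ \emph{clash} if $|i-j|\ge k$ and $|\gamma_i-\gamma_j|<r$. Call an index, or the corresponding vertex of a segment, \emph{bad} if it takes part in a clash. Let $\beta(\gamma)$ be the number of bad indices.

\begin{lemma}[Counting segments]
\label{lemma-count}
The sum of $2^{\beta(\gamma)}$ over all segments with a given starting point is at most $D^N(1+CD^{-2})^N$.
\end{lemma}

\begin{proof}
The sum is at most $D^N\bE\,2^\beta$, where $\gamma$ is now a simple random walk with $N$ vertices. Let $\beta^-$ and $\beta^+$ count the indices that clash with an earlier and a later index, respectively. They have the same law by time reversal. So the Cauchy--Schwarz inequality gives $\bE\,2^\beta\le\bE\,4^{\beta^-}$.

Given $\gamma_1,\dots,\gamma_{i-k}$, the probability that $i$ clashes with an earlier index is at most $N(D+1)^r\fp_k\le D^{-2}$. Split the indices into their $k$ residue classes modulo $k$. H\"older's inequality across the classes and successive conditioning within each class give $\bE\,4^{\beta^-}\le(1+4^kD^{-2})^N$.
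\end{proof}

The effect of bad vertices is limited by the following bound, in which $\|\cdot\|$ is the $\ell^2$-norm.

\begin{lemma}[Small sets]
\label{lemma-small}
If $f$ is supported on at most $N$ points, then
\begin{equation}
\langle f,(g-I)f\rangle\le CD^{-1/3}\|f\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|f\|=1$, so that $\langle f,\sP^jf\rangle\le N\fp_j$. Jensen's inequality for the spectral measure of $f$ gives
\[
\|\sP f\|^{18}\le\langle f,\sP^{18}f\rangle\le N\fp_{18}\le CD^{-6}.
\]
Hence $\langle f,\sP^jf\rangle\le\|\sP f\|\le CD^{-1/3}$ for all $j\ge1$. We use this for $j<r$. The terms with $j\ge r$ add up to at most $N(Dr)^{-5}$ by Lemma~\ref{lemma-green}.
\end{proof}

\subsection{Trees of segments}
Define families of finite sets by $\TT_0(x):=\{\{x\}\}$ and
\[
\TT_j(x):=\bigl\{T\cup T'\colon T\in\TT_{j-1}(x),\ T'\in\TT_{j-1}(y),\ |y-x|=10^jN\bigr\}.
\]
By induction, every infinite connected set that contains $x$ contains a member of $\TT_n(x)$. Since $|\TT_j(0)|\le(3\cdot10^jN)^d\,|\TT_{j-1}(0)|^2$, we have
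\begin{equation}
\label{E:trees}
|\TT_n(0)|\le\exp\bigl(C\,2^nD\log D\bigr).
\end{equation}

\begin{lemma}[Open trees]
\label{lemma-tree}
Let $T\in\TT_n(0)$, let $\gamma^x$ be a segment starting at $x$ for each $x\in T$, and let $A$ be the union of these segments. Then
\begin{equation}
\PP(A\subseteq\OO)\le\prod_{x\in T}2^{\beta(\gamma^x)}\bigl[(1+C/D)\,\rho e^{-\sigma u}\bigr]^N.
\end{equation}
\end{lemma}

\begin{proof}
The segments attached to a member of $\TT_{j-1}(x)$ lie within distance $N\sum_{i<j}10^i\le10^jN/9$ of $x$. So the two groups of segments joined at stage $j$ are at distance at least $10^jN/2$. In particular, $|T|=2^n$ and the segments are disjoint.

Write $g_A=I+K+K'$, where $K'$ consists of the entries indexed by clashing pairs within a segment. By Lemma~\ref{lemma-green}, a row sum of $K$ has the following contributions:
\begin{itemize}
\item at most $3/D+CD^{-2}$ from the diagonal and the neighbors in the segment;
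\item at most $CD^{-2}$ from the indices of the same segment with $2\le|i-j|<k$;
\item at most $N(Dr)^{-5}\le D^{-2}$ from the remaining indices of that segment;
\item at most $\sum_{j\ge1}2^{j-1}N(D\,10^jN/2)^{-5}\le D^{-2}$ from the other segments.
\end{itemize}
As $K$ is symmetric with non-negative entries, its norm is at most $3/D+CD^{-2}$.

The entries of $K'$ are bounded by those of $g-I$, and they vanish unless both vertices are bad and in the same segment. Lemma~\ref{lemma-small}, applied to the bad vertices of each segment, gives $\langle f,K'f\rangle\le CD^{-1/3}\sum_{x\text{ bad}}f_x^2$ for $f\ge0$. Taking $\mu=f$ in \eqref{E:var}, we obtain
\[
\EE_A(f)\ge\|f\|^2-\langle f,(K+K')f\rangle\ge\sum_{x\in A}\sigma_xf_x^2,\qquad f\ge0,
\]
where $\sigma_x:=\sigma-CD^{-1/3}$ at bad vertices and $\sigma_x:=\sigma-CD^{-2}$ at the others.

By \eqref{E:range}, the quantity $\sigma_x^{-1}e^{(\sigma-\sigma_x)u}$ is at most $2$ at bad vertices and at most $1+C/D$ at the others. The claim now follows from Lemma~\ref{lemma-first}.
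\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(2)]
If the component of the origin in $\OO$ is infinite, then for every $n$ it contains a set $A$ as in Lemma~\ref{lemma-tree}. By that lemma, Lemma~\ref{lemma-count} and \eqref{E:trees}, this has probability at most
\[
\Bigl(e^{CD\log D}\bigl[(1+C/D)\,D\rho e^{-\sigma u}\bigr]^N\Bigr)^{2^n}.
\]
Here $D\rho e^{-\sigma u}=(1+C_0/D)^{-1}$. If $C_0$ is large enough, the square bracket is at most $e^{-1/D}$. The bound is then at most $\exp(-2^n(D^2-CD\log D))$, which tends to zero as $n\to\infty$.
\end{proof}

\section{Critical values}
\label{sec7}
Lemma~\ref{lemma-green} gives
\begin{equation}
\label{E:g0}
\frac1{g_0}=\sigma+\frac2D+O(D^{-2}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-vac}]
Theorem~\ref{thm-main} in case (V) with $\rho=1$ shows $|e^{\sigma u_*}-D|\le C_0$. Hence $\sigma u_*=\log D+O(1/D)$, which implies \eqref{E:ustar}. By \eqref{E:g0},
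\[
p_{\rm c}^{\rm vac}=e^{-u_*/g_0}=\frac1D\,e^{-2u_*/D}\bigl(1+O(1/D)\bigr).
\]
Expanding the exponential gives \eqref{E:pvac}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gff}]
The function $h\mapsto e^{\sigma h^2/2}/R(h)$ increases continuously from $2$ to infinity on $[0,\infty)$. By Theorem~\ref{thm-main} in case (G), its value at $h_*$ is within $C_0$ of $D$. This is \eqref{E:hstar}.

Since $R(h)\sim(\sqrt{2\pi}\,h)^{-1}$ as $h\to\infty$, we first get $h_*^2\sim2\log D$ and then
\begin{equation}
\label{E:hsq}
h_*^2=2\log D-\log(4\pi\log D)+o(1).
\end{equation}
Together with \eqref{E:ustar}, this proves \eqref{E:gap}. Finally, \eqref{E:R}, \eqref{E:g0} and \eqref{E:hstar} yield
\[
p_{\rm c}^{\rm GFF}=R\bigl(h_*/\sqrt{g_0}\bigr)\,e^{-h_*^2/(2g_0)}=\frac1D\,e^{-h_*^2/D}\bigl(1+O(1/D)\bigr).
\]
Inserting \eqref{E:hsq} gives \eqref{E:pgff}.
\end{proof}

\begin{thebibliography}{99}

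\bibitem{AB} Y.~Abe and M.~Biskup. Exceptional points of two-dimensional random walks at multiples of the cover time. \emph{Probab. Theory Related Fields} 183 (2022).

\bibitem{BLM} J.~Bricmont, J.~L.~Lebowitz and C.~Maes. Percolation in strongly correlated systems: the massless Gaussian field. \emph{J. Statist. Phys.} 48 (1987).

\bibitem{CD} J.~T.~Cox and R.~Durrett. Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas. \emph{Math. Proc. Cambridge Philos. Soc.} 93 (1983).

\bibitem{DPR} A.~Drewitz, A.~Pr\'evost and P.-F.~Rodriguez. The sign clusters of the massless Gaussian free field percolate on $\Z^d$, $d\ge3$ (and more). \emph{Comm. Math. Phys.} 362 (2018).

\bibitem{DR} A.~Drewitz and P.-F.~Rodriguez. High-dimensional asymptotics for percolation of Gaussian free field level sets. \emph{Electron. J. Probab.} 20 (2015).

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023).

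\bibitem{DGRST} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

\bibitem{HM} M.~Heydenreich and K.~Matzke. Expansion for the critical point of site percolation: the first three terms. \emph{Combin. Probab. Comput.} 31 (2022).

\bibitem{K64} H.~Kesten. On the number of self-avoiding walks. II. \emph{J. Math. Phys.} 5 (1964).

\bibitem{K90} H.~Kesten. Asymptotics in high dimensions for percolation. In \emph{Disorder in Physical Systems}, Oxford University Press, 1990.

\bibitem{Lupu} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).

\bibitem{ML} V.~I.~Marinov and J.~L.~Lebowitz. Percolation in the harmonic crystal and voter model in three dimensions. \emph{Phys. Rev. E} 74 (2006).

\bibitem{Rath} B.~R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20 (2015).

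\bibitem{RS} P.-F.~Rodriguez and A.-S.~Sznitman. Phase transition and level-set percolation for the Gaussian free field. \emph{Comm. Math. Phys.} 320 (2013).

\bibitem{SS} V.~Sidoravicius and A.-S.~Sznitman. Percolation for the vacant set of random interlacements. \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{S10} A.-S.~Sznitman. Vacant set of random interlacements and percolation. \emph{Ann. of Math.} 171 (2010).

\bibitem{S11a} A.-S.~Sznitman. A lower bound on the critical parameter of interlacement percolation in high dimension. \emph{Probab. Theory Related Fields} 150 (2011).

\bibitem{S11b} A.-S.~Sznitman. On the critical parameter of interlacement percolation in high dimension. \emph{Ann. Probab.} 39 (2011).

\bibitem{S12} A.-S.~Sznitman. An isomorphism theorem for random interlacements. \emph{Electron. Commun. Probab.} 17 (2012).

\end{thebibliography}

\end{document}
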